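\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{idea}{Main ideas and organization of the paper}
\newtheorem*{notation}{Notations}
\numberwithin{equation}{section}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathbb{T}}

\title[Torus symmetry of conformally K\"ahler instantons]{A short proof of torus symmetry for conformally K\"ahler gravitational instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of M.~Li's theorem that Hermitian non-K\"ahler ALF and AF gravitational instantons are toric. It uses neither collapsing theory nor a compactification, and it needs no asymptotic model. We show:
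\begin{itemize}
\item Every Hermitian non-K\"ahler gravitational instanton has an effective holomorphic isometric $T^2$-action.
\item In view of the toric classification of Biquard--Gauduchon, such an instanton is a Kerr, Chen--Teo, Taub-bolt, reversed Taub-NUT or reversed Eguchi--Hanson metric.
\end{itemize}
The symmetry comes from a convexity property of the $SU(\infty)$ Toda equation on the round sphere.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a \emph{gravitational instanton} we mean a connected, complete, non-compact Ricci-flat 4-manifold $(M,h)$ with $\int_M|Rm_h|^2<\infty$. We call it \emph{Hermitian non-K\"ahler} if $h$ is compatible with an integrable complex structure $J$, and the self-dual Weyl curvature $W^+$ for the orientation of $J$ is not identically zero. This is the class studied in \cite{Li}, where it is also called Type II. The known examples are:
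\begin{itemize}
\item ALE: the Eguchi--Hanson metric, with the orientation opposite to the hyperk\"ahler one (``reversed'');
\item ALF: the reversed Taub-NUT metric, and the Taub-bolt metric with either orientation;
\item AF: the Kerr family, including the Schwarzschild metric, and the Chen--Teo family.
\end{itemize}
Aksteiner and Andersson \cite{AA} conjectured that there are no other ALF or AF examples. Biquard and Gauduchon \cite{BG} proved this for toric metrics. Li \cite{Li} then settled the conjecture by showing that every ALF or AF example is toric. Our main result is a new proof of that theorem, with the assumption on the end removed.

\begin{theorem}\label{thm:main}
Every Hermitian non-K\"ahler gravitational instanton has an effective action of $T^2$ by holomorphic isometries. In particular, this holds for ALF and AF instantons with any decay rate.
\end{theorem}

The argument also gives enough control at infinity to apply \cite{BG} as it is stated, and it treats the ALE case directly.

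\begin{theorem}\label{thm:list}
Up to scale, a Hermitian non-K\"ahler gravitational instanton is one of the metrics listed above.
\end{theorem}

For non-Euclidean volume growth, Theorem \ref{thm:list} is due to Li \cite{Li}. The ALE case was proved by Li \cite{LiALE} when the group at infinity lies in $SU(2)$, and by Araneda and Lucietti \cite{AL} for toric metrics. We have not found a proof of the general ALE case in the literature. Li's paper also classifies incomplete ends and describes algebraic compactifications, and we do not address those results.

The only earlier proof of torus symmetry that we know is the one in \cite{Li}. It analyzes the end by Cheeger--Fukaya--Gromov theory, compactifies $M$, proves that a log anticanonical bundle is ample, and classifies the resulting surfaces. This gives a holomorphic torus action. An $L^2$ estimate for $\bar\partial$ and a non-compact version of Calabi's theorem then make the action isometric. We use none of these steps.

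We do share the starting point of \cite{Li}: Derdzi\'nski's K\"ahler metric \cite{De}, the Toda equation of LeBrun and Tod \cite{Le,Tod,BG}, the integral of that equation over a level set, and the division into cases according to whether the extremal vector field is periodic. The closest analytic work is by Chang and Liu \cite{CL}, who build on Li and Liu \cite{LL}. For two Toda solutions on $S^2$ they prove that $\int(e^{w_1}-e^{w_2})_+$ is convex, and they deduce that even boundary data give even solutions. They also use an $H^{-1}$ energy in their estimates. The idea that a nonlinear diffusion operator such as $-\Delta\log$ is monotone in $H^{-1}$ goes back to Brezis \cite{Br}. Our use of weights and gradient spheres is standard for Hamiltonian circle actions \cite{Ka}.

\begin{idea}
The metric $h$ is conformal to a K\"ahler metric whose scalar curvature $s>0$ is the moment map of a Killing field $\K$. If $\K$ is not periodic, the closure of its flow is already a 2-torus. Otherwise there are three steps.
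\begin{itemize}
\item \emph{The sphere at infinity} (Section \ref{subsec:limit}). The Toda equation describes a family of metrics on the quotients of the level sets of $s$. Because $h$ is positive definite, this family is monotone. It therefore has a limit as $s\to0$, which is a round orbifold $S^2/\Gamma$.
\item \emph{Counting cone points} (Section \ref{subsec:count}). At a zero of $\K$ the two weights add up to $s^2$. The Duistermaat--Heckman formula then allows at most two cone points. So $S^2/\Gamma$ has a rotational symmetry.
\item \emph{Convexity} (Section \ref{sec:symmetry}). The $H^{-1}$ norm of the non-symmetric part of the solution is a convex function of $s^3$. It tends to zero at infinity and at the maximum of $s$, so it vanishes.
\end{itemize}
The proof of Theorem \ref{thm:main} ends in Section \ref{sec:symmetry}. Section \ref{sec:classification} is needed only for Theorem \ref{thm:list}.
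\end{idea}

\begin{notation}
We put $\Delta=\operatorname{div}\nabla$ and $\Delta_0=\partial_x^2+\partial_y^2$. Gradients and Hessians on $M$ are taken in the K\"ahler metric $g$. A form is \emph{basic} if it is $\K$-invariant and its contraction with $\K$ is zero. A \emph{transverse metric} is a $\K$-invariant metric on the normal bundle of the orbits of $\K$ in a level set of $s$. The sphere $S^2$ always has curvature one.
\end{notation}

\section{Preliminaries}

Throughout, $(M,h,J)$ is a Hermitian non-K\"ahler gravitational instanton.

\subsection{The K\"ahler metric}

The Riemannian Goldberg--Sachs theorem \cite{AG} and Derdzi\'nski's theorem \cite{De} give the following facts.
\begin{itemize}
\item The function $\lambda=2\sqrt6\,|W^+|_h$ has no zeros, and $g=\lambda^{2/3}h$ is K\"ahler for $J$. Its K\"ahler form $\omega$ spans the simple eigenspace of $W^+$.
\item The scalar curvature $s$ of $g$ satisfies $|s|^3=\lambda$. The field $\K=J\nabla s$ is holomorphic, and it is Killing for both $g$ and $h$.
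\end{itemize}
By the $\epsilon$-regularity theorem of Cheeger and Tian \cite{CT}, finite energy implies quadratic curvature decay. So $s\to0$ at infinity. This is our only use of the energy bound, and for ALF or AF metrics it is immediate from the definition.

Since $h=s^{-2}g$ is scalar-flat, the formula for a conformal change gives
\begin{equation}\label{eq:yamabe}
\Delta_g(1/s)=\tfrac16 .
\end{equation}
If $s$ were negative, $1/s$ would attain a maximum, which contradicts \eqref{eq:yamabe}. Thus $s$ is a proper map from $M$ to $(0,s_0]$, where $s_0=\max s$.

The holomorphic isometries of $h$ preserve the compact set $Z=\{s=s_0\}$, so they form a compact group. The closure $\T$ of the flow of $\K$ is therefore a torus. It fixes each point of $Z$ and so embeds in $U(2)$. Hence $\T=S^1$ or $\T=T^2$.

\subsection{Critical points}\label{subsec:critical}

The function $s$ is the moment map of a Killing field, so it is Morse--Bott \cite{Fr}. At a critical point its Hessian commutes with $J$. Write the eigenvalues as $-\alpha_1/12$ and $-\alpha_2/12$, each of multiplicity two, and call $\alpha_1,\alpha_2$ the \emph{weights}. The linearized flow of $\K$ is $\zeta_j\mapsto e^{-i\alpha_jt/12}\zeta_j$. At a critical point, \eqref{eq:yamabe} reads $\Delta_gs=-s^2/6$, that is,
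\begin{equation}\label{eq:weights}
\alpha_1+\alpha_2=s^2 .
\end{equation}

So every critical point is either a local maximum or a \emph{saddle}, with weights $(-k,m)$ and $0<k<m$. The gradient lines that rise from a saddle $P$ form, together with $P$, a $\K$-invariant complex disc $C_P^+$ on which $\K$ has period $24\pi/k$. Those that rise to $P$ form a disc $C_P^-$ on which the period is $24\pi/m$. Each disc meets the nearby level sets on its side of $P$ in a single orbit.

As $t$ decreases, the set $\{s\ge t\}$ gains a component at each local maximum and a 2-handle at each saddle. Attaching a 2-handle never joins two components and never disconnects the boundary. Since $M$ is connected, we conclude that:
\begin{itemize}
\item $Z$ is a point or a connected complex curve, and it contains all local maxima;
\item the regular level sets of $s$ are connected;
\item the map $\pi_1(Z)\to\pi_1(M)$ is onto.
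\end{itemize}

Replacing $h$ by $c^2h$ multiplies $\K$ by $c^{-4/3}$. \emph{When $\T=S^1$, we scale $h$ so that $\K$ has period $24\pi$.} The two weights at each critical point are then coprime integers. By \eqref{eq:weights}, all critical values are at least $1$, so the critical set is compact. The isotropy groups along $C_P^+$ and $C_P^-$, away from $P$, have orders $k$ and $m\ge2$.

\subsection{The local ansatz}

Near a point where $\K\neq0$, choose a holomorphic function $z=x+iy$ with $\K z=0$ and $dz\ne0$. It is constant along the gradient lines of $s$. Put $W=|\K|_g^{-2}$ and $\eta=Wg(\K,\cdot)$. LeBrun's ansatz (\cite[\S2]{Le}, see also \cite[\S3.1]{BG}) states that, for some function $v(s,x,y)$,
\begin{gather*}
g=W\,ds^2+W^{-1}\eta^2+We^v|dz|^2,\qquad \omega=ds\wedge\eta+We^v\,dx\wedge dy,\\
d\eta=(We^v)_s\,dx\wedge dy+(W_x\,dy-W_y\,dx)\wedge ds,\qquad (e^v)_{ss}+\Delta_0v=-sWe^v .
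\end{gather*}
The last equation says that the scalar curvature of $g$ is $s$.

Set $V=s^2W=|\K|_h^{-2}$ and $e^w=s^{-2}e^v$. Then
$\Delta_g(1/s)=(We^v)^{-1}\partial_s(-s^{-2}e^v)=-w_s/V$,
so \eqref{eq:yamabe} becomes
\begin{equation}\label{eq:V}
w_s=-V/6<0 .
\end{equation}
Substituting this above, and writing $\varrho=1/s$, we obtain
\begin{gather}
s^2(e^w)_{ss}-2s(e^w)_s+2e^w+\Delta_0w=0,\label{eq:toda}\\
h=V\big(d\varrho^2+\varrho^2e^w|dz|^2\big)+V^{-1}\eta^2,\label{eq:h}\\
d\eta=-6(e^w)_{ss}\,dx\wedge dy+s^{-2}(V_x\,dy-V_y\,dx)\wedge ds.\label{eq:deta}
\end{gather}
Equation \eqref{eq:toda} is a form of the $SU(\infty)$ Toda equation. The transverse metric $e^w|dz|^2$ does not depend on the choice of $z$.

\section{The sphere at infinity}

\subsection{The limit metric}\label{subsec:limit}

Suppose that the critical set of $s$ is compact, as it is when $\T=S^1$. Fix $\epsilon>0$ below all critical values, and put $L=\{s=\epsilon\}$ and $\eta_L=\eta|_L$. The gradient lines identify $\{s\le\epsilon\}$ with $(0,\epsilon]\times L$. We can then regard $e^w|dz|^2$ as a family of transverse metrics on $L$. By \eqref{eq:V}, they increase as $s$ decreases.

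\begin{proposition}\label{prop:limit}
There is a smooth transverse metric $\gamma=e^{w_0}|dz|^2$ of curvature one on $L$ such that $G=e^{w-w_0}$ satisfies $0<G\le1$, and $G\to1$ almost everywhere as $s\to0$. In the variable $\lambda=s^3$, the function $G$ is decreasing and solves
\begin{equation}\label{eq:G}
9\lambda^2G_{\lambda\lambda}+\Delta_\gamma\log G+2G-2=0 .
\end{equation}
\end{proposition}

\begin{proof}
The 2-form $\Delta_0w\,dx\wedge dy$ is a multiple of the curvature form, so it is globally defined on $L$. Its values for two values of $s$ differ by $d\sigma$, with $\sigma$ a basic 1-form. We have $\int_L\eta_L\wedge d\sigma=\int_Ld\eta_L\wedge\sigma=0$, because a basic 3-form on $L$ vanishes. So \eqref{eq:toda} shows that
\[
\mu(s)=\int_L\eta_L\wedge e^w\,dx\wedge dy
\]
satisfies $s^2\mu''-2s\mu'+2\mu=\text{const}$. Hence $\mu$ is a polynomial of degree at most two, and it stays bounded as $s\to0$.

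Let $w_0=\lim_{s\to0}w$. By monotone convergence, $e^w\to e^{w_0}$ in $L^1_{loc}$ of the $z$-plane. Since $w|_{s=\epsilon}\le w\le e^{w_0}$, also $w\to w_0$ in $L^1_{loc}$. Equation \eqref{eq:toda} is invariant under $s\mapsto cs$. Letting $c\to0$ in the solutions $w(cs,z)$, we find that
\[
\Delta_0w_0+2e^{w_0}=0
\]
in the sense of distributions.

A lemma of Brezis and Merle \cite[Corollary 1]{BM} implies that if $f$ and $\Delta_0f$ are locally integrable on a plane domain, then $e^{|f|}\in L^p_{loc}$ for all $p<\infty$. By elliptic regularity, $w_0$ therefore agrees almost everywhere with a smooth function, which we again call $w_0$. It defines a metric of curvature one, and $w\le w_0$ everywhere by continuity. Finally, divide \eqref{eq:toda} by $e^{w_0}$ and use $s^2\partial_s^2-2s\partial_s=9\lambda^2\partial_\lambda^2$ to get \eqref{eq:G}.
\end{proof}

If $\T=S^1$, then $(L/S^1,\gamma)$ is a closed oriented 2-orbifold of curvature one. Thus
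\[
L/S^1=S^2/\Gamma\qquad\text{for a finite group }\Gamma\subset SO(3).
\]
Its cone points are the \emph{exceptional} orbits in $L$, meaning those with nontrivial isotropy.

\subsection{Counting cone points}\label{subsec:count}

We recall the Duistermaat--Heckman formula \cite{DH} in the form we need, together with its usual proof.

\begin{lemma}\label{lem:DH}
Suppose that $\T=S^1$ and that $Z$ is a point. For a regular value $t$, let $\mathcal A(t)>0$ be the integral of $\eta\wedge\omega$ over $\{s=t\}$. Then, for a constant $C>0$,
\begin{equation}\label{eq:DH}
\mathcal S:=\sum_{P\ \mathrm{critical}}\frac{\sqrt{\alpha_1+\alpha_2}}{\alpha_1\alpha_2}=C^{-1}\lim_{t\to0}\mathcal A(t)\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Away from the critical points, $\theta=\omega-d((s-t)\eta)$ is closed and basic. So $d(\eta\wedge\theta)=d\eta\wedge\theta$ is a basic 4-form, and it vanishes. Apply Stokes' theorem to $\eta\wedge\theta=\eta\wedge\omega-(s-t)\eta\wedge d\eta$ on $\{s\ge t\}$, with small balls around the critical points removed. As these balls shrink, the integral of $\eta\wedge\omega$ over their boundaries tends to zero. The integral of $\eta\wedge d\eta$ tends to its value for the linear action, which is a fixed multiple of $1/(\alpha_1\alpha_2)$. Therefore
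\[
\mathcal A(t)=C\sum_{s(P)>t}\frac{s(P)-t}{\alpha_1\alpha_2}.
\]
Taking $t$ near $s_0$ shows that $C>0$. Now let $t\to0$ and use \eqref{eq:weights}.
\end{proof}

\begin{proposition}\label{prop:cyclic}
If $\T=S^1$, then $\Gamma$ is cyclic and $M$ is simply connected.
\end{proposition}

\begin{proof}
Suppose first that $Z$ is a curve. Its weights are $(0,1)$, so $s_0=1$, and there are no other critical points. The action on $L$ is free and $Z\cong L/S^1$. Hence $\Gamma$ is trivial and $Z$ is a sphere, so $M$ is simply connected.

Suppose now that $Z$ is a point, so that $M$ is again simply connected. Let $(p,q)$ be its weights, and put $N=p+q$. Let $\nu$ be the number of entries of $(p,q)$ that exceed $1$. A level set just below $Z$ has $\nu$ exceptional orbits. The gradient flow preserves isotropy groups. So passing a saddle downwards only replaces one orbit of isotropy order $k$ by one of order $m\geq2$. Hence $L$ has $\nu+n$ exceptional orbits, where $n$ is the number of saddles with $k=1$.

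For such a saddle, \eqref{eq:weights} gives $m-1<N$, so $2\le m\le N$. The function $\sqrt{m-1}/m$ decreases for $m\ge2$, and every saddle contributes a negative term to \eqref{eq:DH}. Thus
\[
n\,\frac{\sqrt{N-1}}{N}\le\frac{\sqrt N}{pq},\qquad\text{so}\qquad npq\le N\sqrt{\frac N{N-1}}<N+1 .
\]
The last inequality is equivalent to $N^2>N+1$. As $npq$ is an integer, we get $n\le\frac1p+\frac1q$. Since $p$ and $q$ are coprime, this gives $n=0$ if $\nu=2$, $n\le1$ if $\nu=1$, and $n\le2$ if $\nu=0$. So $S^2/\Gamma$ has at most two cone points. A non-cyclic finite subgroup of $SO(3)$ would give three.
\end{proof}

\section{The symmetry theorem}\label{sec:symmetry}

\subsection{A convexity lemma}

Let $R$ be either $SO(3)$ or the group $SO(2)$ of rotations about an axis. Let $F\subset S^2$ be its fixed set, which is empty or consists of two poles. Write $\bar f$ for the average of a function $f$ over $R$.

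Choose an orthonormal basis of $\{f\in L^2(S^2):\bar f=0\}$ that consists of spherical harmonics $Y_j$, with $\Delta Y_j=-\kappa_jY_j$. These functions have two properties that we need:
\[
\kappa_j\ge2,\qquad Y_j|_F=\overline{Y_j}|_F=0 .
\]

\begin{lemma}\label{lem:convex}
Let $G:(0,\ell)\times(S^2\setminus F)\to(0,1]$ be a smooth solution of \eqref{eq:G} that is decreasing in $\lambda$. Put $b_j(\lambda)=\int_{S^2}GY_j$. Then
\[
D(\lambda)=\|G-\bar G\|_{H^{-1}}:=\Big(\sum_j\kappa_j^{-1}b_j^2\Big)^{1/2}
\]
is a convex function of $\lambda\in(0,\ell)$.
\end{lemma}

\begin{proof}
\emph{Step 1: the poles make no contribution.} Take $0\le\beta\in C_c^\infty(0,\ell)$, and put $\Phi=\int\beta\log G\,d\lambda\le0$. On $S^2\setminus F$ we have
\[
\Delta\Phi=f:=-\int\big[\,9(\lambda^2\beta)''G+\beta(2G-2)\big]\,d\lambda ,
\]
and $f$ is bounded. On a disc around a pole, subtract from $\Phi$ a continuous solution of $\Delta\Psi=f$. The difference is harmonic and bounded above on the punctured disc. By B\^ocher's theorem it is a multiple of $\log|z|$ plus a harmonic function. Hence $\Phi\in L^2(S^2)$, and on the whole sphere $\Delta\Phi$ equals $f$ plus point masses on $F$. Since $Y_j$ vanishes on $F$,
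\begin{equation}\label{eq:test}
-\kappa_j\int_{S^2}\Phi\,Y_j=\int_{S^2}f\,Y_j .
\end{equation}

If $\int\beta=1$ and $\lambda$ lies below the support of $\beta$, then $\Phi\le\log G(\lambda,\cdot)\le0$ by monotonicity. So $\log G$ is dominated by an $L^2$ function, locally uniformly in $\lambda$. In particular $d_j(\lambda)=\int_{S^2}Y_j\log G$ is continuous. As $\beta$ varies, \eqref{eq:test} shows that $b_j$ is of class $C^2$ and
\[
9\lambda^2b_j''=\kappa_jd_j-2b_j .
\]

\emph{Step 2: the sign.} Put $Q=\sum_j\kappa_j^{-1}b_jb_j''$ and $\psi(t)=\log t-t$. By $\kappa_j\ge2$ and Parseval's identity,
\[
9\lambda^2Q\ \ge\ \sum_jb_j(d_j-b_j)=\int_{S^2}(G-\bar G)\,\psi(G)=\int_{S^2}(G-\bar G)\big(\psi(G)-\psi(\bar G)\big)\ \ge\ 0 .
\]
The second equality holds because, on each orbit of $R$, the function $\psi(\bar G)$ is constant and $G-\bar G$ has mean zero. The last inequality holds because $\psi$ is increasing on $(0,1]$.

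\emph{Step 3: convexity.} For $\delta>0$, put $D_n=(\delta+\sum_{j\le n}\kappa_j^{-1}b_j^2)^{1/2}$, and let $Q_n$ be the $n$-th partial sum of $Q$. The Cauchy--Schwarz inequality gives $D_n''\ge Q_n/D_n$. By Bessel's inequality, $Q_n$ and $D_n$ are bounded locally in $\lambda$, uniformly in $n$. Letting $n\to\infty$, we see that the continuous function $(\delta+D^2)^{1/2}$ has nonnegative second derivative in the sense of distributions. So it is convex, and we let $\delta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{subsec:proof}

If $\T=T^2$, there is nothing to prove. Suppose that $\T=S^1$. By Proposition \ref{prop:cyclic}, $\Gamma$ lies in the group $R=SO(2)$ of rotations about some axis. The points of $S^2\setminus F$ correspond to free orbits in $L$.

\emph{Extending $G$ to the interior.} A gradient line that rises from a free orbit in $L$ converges to a critical point. This point is not a saddle $P$, because the isotropy along $C_P^-$ is nontrivial. So the line reaches $Z$. The coordinate $z$ extends holomorphically along these lines, because the gradient flow is holomorphic. Hence $G=e^{w-w_0}$ extends to all of
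\[
\{0<s<s_0\}\times(S^2\setminus F),
\]
and it solves \eqref{eq:G} there. It is decreasing in $s$ by \eqref{eq:V}, so $G\le1$ throughout.

\emph{The two ends of the interval.} As $s\to0$, we have $G\to1$ almost everywhere. Near $Z$, the Morse--Bott property gives $V^{-1}=s^{-2}|\nabla s|_g^2\le C(s_0-s)$. By \eqref{eq:V},
\[
\partial_s\log G\le-\frac{1}{6C(s_0-s)},
\]
so $G\to0$ as $s\to s_0$. In both limits $G-\bar G\to0$ in $L^2$, by dominated convergence. The nonnegative convex function $D$ of Lemma \ref{lem:convex} therefore tends to zero at both ends of $(0,s_0^3)$. Hence $D\equiv0$, and $G$ is invariant under rotations.

\emph{The second Killing field.} Choose the local coordinate $z$ so that $\partial_y$ generates the rotations. Then $w$ is independent of $y$. By \eqref{eq:V} and \eqref{eq:deta}, so are $V$ and $d\eta$. Let $Y$ be the lift of $\partial_y$ with $\eta(Y)=0$. The 1-form $\iota_Yd\eta$ is closed and basic, so locally it equals $d\phi$ with $\K\phi=0$. The field $X=Y-\phi\K$ preserves $s$, $dz$, $w$, $V$ and $\eta$. By \eqref{eq:h}, it is a local Killing field of $h$, and it is independent of $\K$.

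Einstein metrics are real analytic \cite{DK}. By Nomizu's theorem \cite{No}, a Killing field on a connected open subset of a simply connected analytic Riemannian manifold extends to the whole manifold. So $X$ extends to $M$, by Proposition \ref{prop:cyclic}. Its flow preserves $W^+$, and therefore preserves $s$, $J$ and $\K$. Thus $X$ and $\K$ generate a connected abelian subgroup of the compact group of holomorphic isometries. The closure of this subgroup is a torus of dimension at least two. \qed

\medskip
In both cases we obtain a $T^2$-action that contains the flow of $\K$.

\section{The classification}\label{sec:classification}

We now prove Theorem \ref{thm:list}. Both cases, $\T=S^1$ and $\T=T^2$, are allowed.

\subsection{Saddles}

\begin{lemma}\label{lem:saddles}
No gradient line joins two saddles, and the critical set of $s$ is compact.
\end{lemma}

\begin{proof}
Suppose that a gradient line rises from a saddle $P$, with weights $(-k,m)$, to a saddle $P'$. The flow of $\K$ permutes the lines in $C_P^+$ transitively, and likewise those in $C_{P'}^-$. So $C_P^+\cup C_{P'}^-$ is a smooth holomorphic sphere, and $P'$ has weights $(-k',k)$ for some $k'>0$.

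The flow of $\K$ at time $24\pi/k$ fixes this sphere pointwise. It acts on the normal bundle by a holomorphic function, which must be constant. Comparing the values at $P$ and $P'$ shows that $(m+k')/k$ is an integer. But \eqref{eq:weights} gives $0<m-k<k-k'$, so $k<m+k'<2k$. This is a contradiction.

Compactness is already known when $\T=S^1$. If $\T=T^2$, the weights at $Z$ are rationally independent. So $Z$ is a point, and a nearby level set contains exactly two closed orbits of $\K$. By the first part, each disc $C_P^+$ reaches this level set, and it meets it in a closed orbit. So there are at most two saddles.
\end{proof}

\subsection{Expansion at infinity}

Proposition \ref{prop:limit} now applies in both cases. The transverse metric $\gamma$ has a developing map $\pi:\widetilde L\to S^2$ on the universal cover of $L$. This map is a Riemannian submersion for the complete metric $\eta_L^2+\gamma$, so it is a fibre bundle. Its fibres are connected because $S^2$ is simply connected, so they are the orbits of $\K$. We may therefore view $G$ and $V$ as functions on $(0,\epsilon]\times S^2$.

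Write $O'(s^c)$ for a function or basic form that is $O(s^c)$, measured with $\gamma$, together with all its derivatives in $s\partial_s$ and $\nabla_\gamma$. Let $dA$ be the area form of $\gamma$.

\begin{proposition}\label{prop:expansion}
There are constants $a,b$, with $a>0$ or $a=0>b$, such that
\[
G=1-as+bs^2+O'(s^{5/2}),\qquad V=\frac{6a-12bs}{1-as+bs^2}+O'(s^{3/2}),\qquad \eta=\eta_0+O'(s^{1/2}).
\]
Here $\eta_0$ is a 1-form on $L$ with $\eta_0(\K)=1$ and $d\eta_0=-12b\,dA$.
\end{proposition}

\begin{proof}
Take $R=SO(3)$. Averaging \eqref{eq:G} over $S^2$ gives $\bar G=1-as+bs^2$. The signs of $a$ and $b$ follow because $\bar G$ is strictly decreasing. By Lemma \ref{lem:convex}, $D$ is convex. It is also bounded and tends to $0$ as $\lambda\to0$. Hence $D\le C\lambda=Cs^3$.

By monotonicity, $G$ lies between two positive constants. In the variable $\tau=\log s$, the bounded function $u=\log G$ solves the uniformly elliptic equation
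\[
\partial_\tau(e^uu_\tau)-3e^uu_\tau+\Delta_\gamma u=2-2e^u .
\]
The De Giorgi--Nash and Schauder estimates on cylinders of unit length give $G=O'(1)$. So $f=\Delta_\gamma^{-1}(G-\bar G)$ is $O'(1)$, while $\|f\|_{L^2(S^2)}\le D\le Cs^3$. On each such cylinder we have the interpolation inequality $\|f\|_{C^j}\le C\|f\|_{L^2}^{5/6}\|f\|_{C^{l}}^{1/6}$, for $l$ large depending on $j$. It gives $f=O'(s^{5/2})$, and so $G-\bar G=O'(s^{5/2})$.

The expansion of $V=-6G_s/G$ follows. Its leading term is constant on $S^2$, so \eqref{eq:deta} gives
\[
\partial_s\eta=-s^{-2}(V_x\,dy-V_y\,dx)=O'(s^{-1/2}).
\]
This is integrable at $s=0$, which gives $\eta_0$. Finally, $d\eta_0=\lim_{s\to0}(-6G_{ss})\,dA=-12b\,dA$.
\end{proof}

\subsection{The ALF and AF cases: \texorpdfstring{$a>0$}{a>0}}

We use the following published result.

\begin{theorem}[Biquard--Gauduchon {\cite[Theorem A]{BG}}]\label{thm:BG}
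Let $(M,h)$ be a smooth complete Hermitian non-K\"ahler Ricci-flat 4-manifold with an effective isometric $T^2$-action. Assume the following.
\begin{itemize}
\item $M$ has one end $(r_0,\infty)\times L$, where $L$ is $S^1\times S^2$, $S^3$, or a finite quotient of one of these.
\item $L$ carries a vector field $T$, a 1-form $\hat\eta$ with $\hat\eta(T)=1$ and $\iota_Td\hat\eta=0$, and a $T$-invariant metric $\gamma$ of curvature one on $\ker\hat\eta$.
\item On the end, $T^2$ acts through an action on $L$ that preserves $(\hat\eta,T,\gamma)$, and $T$ is one of its infinitesimal generators.
\item $h=dr^2+r^2\gamma+\hat\eta^2+e$, where $|\nabla^je|=O(r^{-1-j})$ for all $j\geq0$ in the model metric.
\end{itemize}
Then $h$ is a Kerr, Chen--Teo, Taub-bolt or reversed Taub-NUT metric.
\end{theorem}

Suppose that $a>0$, and put
\[
r=\sqrt{6a}\,\varrho,\qquad T=\sqrt{6a}\,\K,\qquad \hat\eta=\eta_0/\sqrt{6a}.
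\]
The torus of Theorem \ref{thm:main} contains the flow of $\K$. It preserves $s$, the gradient lines, $\eta$ and $e^w|dz|^2$, so it preserves $(\hat\eta,T,\gamma)$. A closed orientable 3-manifold with an effective $T^2$-action is $T^3$, $S^1\times S^2$, $S^3$ or a lens space \cite{OR}. Here $T^3$ is excluded, because a line or circle bundle $\widetilde L\to S^2$ is not contractible.

It remains to check the decay. Let $\sigma_1,\sigma_2$ be a local basic orthonormal coframe for $\gamma$. By \eqref{eq:h} and Proposition \ref{prop:expansion}, the components of $e$ in the coframe $(dr,r\sigma_1,r\sigma_2,\hat\eta)$ are $\K$-invariant and $O'(s)$. So are the connection coefficients of the model metric in this coframe. Each covariant derivative therefore gains a factor $r^{-1}$, and Theorem \ref{thm:BG} applies.

\subsection{The ALE case: \texorpdfstring{$a=0$}{a=0}}

Now $b\ne0$. If the fibres of $\pi$ were lines, then $\pi$ would have a section. Pulling back $\eta_0$ by it would make $dA$ exact on $S^2$. So the fibres are circles, all orbits in $L$ are closed, and $\T=S^1$. By Proposition \ref{prop:cyclic}, $\Gamma=\mathbb Z_m$ for some $m\ge1$.

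Suppose that $Z$ is a point, with weights $(p,q)$. Since $V\to0$, we have $\mathcal A(t)=\int_LVG\,\eta_L\wedge dA\to0$. So $\mathcal S=0$ in \eqref{eq:DH}. We compute $\mathcal S$ in a second way.

By Lemma \ref{lem:saddles}, for each saddle $P$ the disc $C_P^-$ reaches $L$ and the disc $C_P^+$ reaches $Z$. So the weights at $P$ are $(-k,m)$, with $k\in\{1,p,q\}$. If $p>1$, the orbit of isotropy order $p$ near $Z$ descends either to a saddle with $k=p$, or to $L$, in which case $p=m$. The same holds for $q$. If $m\ge2$, then $\nu+n=2$ in the proof of Proposition \ref{prop:cyclic}. So there is one saddle with $k=1$ for each entry of $(p,q)$ that equals $1$. If $m=1$, then $p=q=1$ and there are no saddles. In every case $m\ge\max(p,q)$ and
\[
\mathcal S=\frac{\sqrt{p+q}}{pq}-\frac{\sqrt{m-p}}{pm}-\frac{\sqrt{m-q}}{qm}.
\]
By the Cauchy--Schwarz inequality,
\[
\big(q\sqrt{m-p}+p\sqrt{m-q}\big)^2\le(p+q)\big(q(m-p)+p(m-q)\big)<(p+q)m^2 .
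\]
The last step uses $m^2-q(m-p)-p(m-q)=(m-p)(m-q)+pq>0$. Hence $\mathcal S>0$, which is a contradiction.

So $Z$ is a curve. As in Proposition \ref{prop:cyclic}, $s_0=1$, there are no other critical points, and $\Gamma$ is trivial. Then $G$ is smooth on all of $(0,1)\times S^2$, and the argument of Section \ref{subsec:proof} applies with $R=SO(3)$. It gives $G=\bar G=1+bs^2$, and $b=-1$ because $G\to0$ as $s\to1$.

Thus $V=12s/(1-s^2)$ and $d\eta=12\,dA$. The form $\sigma=\eta/12$ has period $2\pi$ on the orbits and satisfies $d\sigma=dA$. With $r^2=48/s$, formula \eqref{eq:h} becomes
\[
h=\frac{dr^2}{1-48^2r^{-4}}+\frac{r^2}4\Big(\gamma+\big(1-48^2r^{-4}\big)\sigma^2\Big).
\]
This is the Eguchi--Hanson metric. Its orientation is the reversed one, since $W^+\neq0$. This completes the proof of Theorem \ref{thm:list}. \qed

\end{document}
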